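\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[paper=letterpaper,margin=1in]{geometry}
\usepackage{times}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REL}{\mathrm{REL}}
\newcommand{\tm}{\mathrm{time}}

\title{Near-Optimal Approximation of Flow Time on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study scheduling on unrelated machines when the completion time of each job
is measured from its release. For every fixed $\epsilon>0$ we give a
polynomial-time $O((\log\log n)^{1+\epsilon})$-approximation for maximum flow
time, an exponential improvement on the previous bound of $O(\sqrt{\log n})$.
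For total flow time we obtain the ratio
$O((\log\log n)^{1+\epsilon}\min\{\log n,\log P\})$, where $P$ is the spread of
the processing times. Both ratios are within a power of $\log\log n$ of the known
hardness bounds. They follow from a new algorithm that rounds a fractional
assignment while controlling the load of every machine in every time interval.
\end{abstract}

\section{Introduction}

An instance of unrelated machine scheduling has $n$ jobs and $m$ machines. Job
$j$ is released at time $r_j$ and needs $p_{ij}\in(0,\infty]$ units of processing
if it is placed on machine $i$. A job may be preempted but may not change
machines. If it completes at time $C_j$, its \emph{flow time} is $C_j-r_j$. We
want to minimize either the largest flow time or the sum of the flow times. We
write $P\ge2$ for a bound on the ratio of any two finite processing times.

For all such objectives, the obstacle to rounding a relaxation is that the work
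placed ahead of a job fluctuates around its fractional value. Bansal, Srinivasan
and Svensson~\cite{BSS} reduced the variance of these fluctuations by a constant
factor, and thereby beat the ratio $3/2$ for weighted completion time. Later work
has lowered that ratio to about $1.32$~\cite{Li,TX}. Flow time is far more
demanding. An error can no longer be charged to the time that has already
elapsed, so the fluctuations must stay comparable to a single job, however long
the schedule is.

Accordingly, much less is known. Bansal and Kulkarni~\cite{BK} gave the ratios
$O(\log n)$ for maximum flow time and $O(\log n\cdot\min\{\log n,\log P\})$ for
total flow time. Bansal, Rohwedder and Svensson~\cite{BRS} reduced both problems
to prefix discrepancy. With Banaszczyk's theorem~\cite{Ban}, this replaces the
factor $\log n$ by $\sqrt{\log n}$ in the integrality gaps, and the algorithm of
Aden-Ali~\cite{AA} makes these bounds constructive. For maximum flow time no
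better algorithm was known even for restricted assignment, where
$p_{ij}\in\{p_j,\infty\}$; see~\cite{MS,LR}. The known hardness factors are $3/2$
for maximum flow time~\cite{LST} and $\Omega(\log P/\log\log P)$ for total flow
time~\cite{GK}. Closing these gaps is posed as a major open question
in~\cite{BRS}.

\paragraph{Our Results:}
We close both gaps up to a power of $\log\log n$.

\begin{theorem}\label{thm:main}
For every fixed $\epsilon>0$ there are randomized polynomial-time algorithms for
unrelated machines with approximation ratio
\begin{enumerate}
\item[(a)] $O((\log\log n)^{1+\epsilon})$ for maximum flow time, and
\item[(b)] $O((\log\log n)^{1+\epsilon}\min\{\log n,\log P\})$ for total flow
time.
\end{enumerate}
\end{theorem}

Remark: Running times and the ratio in (b) are in expectation; the ratio in (a)
always holds. We do not reach a constant ratio in (a). The dependence on $n$
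comes only from the use of Lemma~\ref{lem:game}.

\medskip
The proof has two main ingredients: (i) market prices that turn an unrelated
instance into a restricted assignment instance, and (ii) a rounding algorithm for
restricted assignment that runs many simple strategies in parallel.

\vspace{2mm}
\noindent{\bf Pricing the Machines:}
We let the jobs trade machine time in a linear exchange market. In equilibrium a
job costs the same on all the machines it uses, and this cost serves as a
machine-independent size. Converting cost back to time causes an error wherever
the price of a machine changes. We add traders who profit from exactly these
changes, and the time that they earn absorbs the error.

\vspace{2mm}
\noindent{\bf The Rounding Algorithm:}
We round the jobs in order of release, and cancel the effect of each decision by
slightly changing later jobs. A \emph{scheme} is a rule for doing so on some of
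the jobs. Schemes can be added, so by linear programming duality it is enough to
find, for any values on the jobs and any costs on the errors, one scheme whose
value exceeds its cost. When the jobs have similar values, we obtain one from
short cycles and a local-lemma strategy. We then reduce to this case with a random
tree of coalescing walks. The outcome is the following theorem.

\begin{theorem}\label{thm:round}
For every fixed $\epsilon>0$ there is $\Lambda=O((\log\log n)^{1+\epsilon})$ with
the following property. Let $x$ be a fractional assignment of jobs $1,\dots,n$,
and let $p_i^{\max}=\max\{p_{ij}:x_{ij}>0\}<\infty$. A randomized polynomial-time
algorithm outputs an integral assignment $X$, supported on the support of $x$,
such that for every machine $i$:
\begin{enumerate}
\item[(a)] $\sum_{j=s}^tp_{ij}(X_{ij}-x_{ij})\le\Lambda\,p_i^{\max}$ for all
$s\le t$, with probability $1$;
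\item[(b)] $\E\big[\sum_jp_{ij}X_{ij}\big]\le\sum_jp_{ij}x_{ij}$.
\end{enumerate}
\end{theorem}

Several tools are borrowed. Keeping a whole interval of safe moves is suggested
by Banaszczyk's transform~\cite{Ban} and by the recent proofs of the Koml\'os
conjecture~\cite{GFL,KL}. Letting later signs correct earlier ones appears
in~\cite{ALS,Steinitz}. Lemma~\ref{lem:game} combines Spencer's
potential~\cite{Sp} with Beck's division into a big game and small
games~\cite{Beck91,Beck08} and Alon's witness sets~\cite{Alon}.
Lemma~\ref{lem:local} builds on the greedy spanner~\cite{ADD}. The passage from
signs to fractional assignments, and from there to flow time,
follows~\cite{LSV,BK,BRS}.

\section{Preliminaries and Limitations}

Logarithms are to base $2$, and constants may depend on $\epsilon$. We assume
that $n$ and the parameter $N$ below are at least $16$.

\vspace{2mm}
\noindent{\bf The relaxation for maximum flow time:}
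As in~\cite{BK,BRS}, we compute the least $F$ for which there is a fractional
assignment $x$ with $x_{ij}=0$ whenever $p_{ij}>F$, and
\begin{equation}\label{eq:lp}
\sum_{j:\,r_j\in[t',t]}p_{ij}x_{ij}\le t-t'+F
\qquad\text{for all $i$ and all release times $t'\le t$.}
\end{equation}
An optimal schedule satisfies these constraints with $F=\OPT$, so $F\le\OPT$.

\vspace{2mm}
\noindent{\bf The relaxation for total flow time:}
Job $j$ has \emph{size class} $k$ on machine $i$ if $p_{ij}\in(2^{k-1},2^k]$.
For a fractional assignment $x$ let
\[
V^x_{ik}(t)=\max_{t'\le t}\Big(\sum_{j:\,r_j\in[t',t],\ p_{ij}\le2^k}
p_{ij}x_{ij}-(t-t')\Big),\qquad
\REL(x)=\sum_{i,j}p_{ij}x_{ij}+\sum_{i,k}2^{-k}\!\int V^x_{ik}(t)\,dt,
\]
where $k$ runs over the size classes that occur. Thus $V^x_{ik}(t)$ is the work of
class at most $k$ left on machine $i$ at time $t$ if that work has priority. In
any schedule with assignment $X$, the unfinished jobs of class at most $k$ have
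total size at least $V^X_{ik}(t)$. So $\sum_k2^{-k}V^X_{ik}(t)$ is at most twice
the number of unfinished jobs on $i$, and $\min\REL\le3\,\OPT$. The function
$\REL$ is convex. Its values and subgradients are easy to compute, because
$V^x_{ik}$ is piecewise linear in $t$ with $O(n)$ pieces. Hence the ellipsoid
method finds $x$ with $\REL(x)\le4\,\OPT$.

\vspace{2mm}
\noindent{\bf Limitation of variance reduction:}
Take two identical machines, release two unit jobs at each integer time, and let
all $x_{ij}=1/2$. Every job can have flow time $1$, but independent rounding
builds a backlog of order $\sqrt n$. A constant-factor gain in the variance does
not change this order. Past errors have to be cancelled.

\vspace{2mm}
\noindent{\bf Schemes:}
An \emph{ordered graph} is a tree together with further edges $1,\dots,r$, called
\emph{chords}. Every edge has a reference orientation, and we identify a walk with
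its signed incidence vector. We write $\one_s$ for the unit vector of chord $s$.
A \emph{correction} for $s$ is a circulation that equals $1$ on $s$ and $0$ on all
earlier chords.

A \emph{scheme} consists of a set $S$ of chords, a correction $F_s$ and a
\emph{tolerance} $\tau_s>0$ for each $s\in S$, a vector $\rho\ge0$ on the edges,
and a polynomial-time strategy for the following game. The chords of $S$ are
played in increasing order. At chord $s$ the strategy offers one of the intervals
$[0,\tau_s]$ and $[-\tau_s,0]$, and an adversary picks $\xi_s$ in it. The strategy
must guarantee
\begin{equation}\label{eq:scheme}
\Big|\sum_{s\in S}\xi_s(F_s-\one_s)\Big|\le\rho\qquad\text{on every edge.}
\end{equation}
We put $\tau_s=0$ for $s\notin S$. On a chord $t$, the sum in~\eqref{eq:scheme}
equals $\sum_{s<t}\xi_sF_s(t)$, which is known before $t$ is played.

\section{Schemes for Jobs of Similar Value}

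In this section we build, in any ordered graph, a scheme that plays half of the
chords and has small average $\rho$. We start with a game on a sparse matrix.

\begin{lemma}\label{lem:game}
Let $\Delta\ge\max\{6,\log N\}$. Let $(a_{is})$ be a matrix with at most $N$
columns and at most $\Delta$ nonzero entries in each row and column. There is a
strategy, running in time polynomial in $N\Delta$, that offers $[0,1]$ or $[-1,0]$
for each column $s$ in turn and guarantees
$|\sum_sa_{is}\xi_s|\le13\sqrt{\ln\Delta}\,\|a_i\|_2$ for every row $i$.
\end{lemma}

\begin{proof}
Delete zero rows and scale the others to norm $1$. Let $b=6\sqrt{\ln\Delta}$ and
$k=\lceil\log N/\log\Delta\rceil$. We use the following fact. If $\omega_l\ge0$
and $f(\xi)=\sum_l\omega_l\exp(c_l\xi-c_l^2/2)$, then $f(0)$ and
$(f(1)+f(-1))/2$ are both at most $\sum_l\omega_l$. By convexity,
\begin{equation}\label{eq:cosh}
f\le\textstyle\sum_l\omega_l\qquad\text{on one of $[0,1]$ and $[-1,0]$.}
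\end{equation}

Each column is played in either the \emph{big} or the \emph{small} game. Let
$y_i=\sum a_{is}\xi_s$ and $v_i=\sum a_{is}^2$, summed over the columns played so
far in the big game. Define $y_i'$ and $v_i'$ in the same way for the small game.
Row $i$ is \emph{dangerous} if $|y_i|\ge b$. A column is played in the small game
exactly when it has a nonzero entry in a dangerous row. Thus $y_i$ stops changing
once $i$ is dangerous, and $|y_i|\le b+1$ throughout.

\emph{The big game.} Two rows are adjacent if some column is nonzero in both. This
graph has degree at most $\Delta^2$. A \emph{witness} is a set of $k$ pairwise
nonadjacent rows, each with a sign $\sigma_i$, that becomes connected when rows at
distance at most $5$ are joined. There are at most
$N\Delta(2e\Delta^{11})^k\le\Delta^{14k}\le(N\Delta)^{14}$ witnesses, and we list
them. Let
\[
\Phi=\sum_{\text{witnesses }Z}\ \prod_{i\in Z}\exp(\sigma_iby_i-b^2v_i/2).
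\]
A column meets at most one row of a witness. So by~\eqref{eq:cosh} we can offer an
interval on which $\Phi$ does not increase. A witness of dangerous rows with the
matching signs would contribute at least $e^{kb^2/2}=\Delta^{18k}$ to $\Phi$.
Hence no witness consists of dangerous rows.

\emph{The small game.} Link two rows if they share a column that has been played
in the small game, counting the current column. Call the resulting components
\emph{clusters}. The potential of a cluster $K$ is
$\sum_{i\in K}\sum_{\sigma=\pm1}\exp(\sigma by_i'-b^2v_i'/2)$. The current column
meets only one cluster, and by~\eqref{eq:cosh} we can keep its potential from
increasing. Clusters only merge, so the potential of $K$ is always at most $2|K|$.

In a cluster $K$ with more than one row, every row is dangerous or adjacent to a
dangerous row of $K$. Take a maximal set $Z$ of pairwise nonadjacent dangerous
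rows of $K$. Every row of $K$ is within distance $2$ of $Z$, so $Z$ is connected
when rows at distance at most $5$ are joined. Therefore $|Z|<k$, and
$|K|\le k(1+\Delta^2+\Delta^4)\le\Delta^6$. It follows that
$\exp(b|y_i'|-b^2/2)\le2\Delta^6$, which gives $|y_i'|\le b$. In total
$|y_i+y_i'|\le2b+1$.

Both conclusions survive if the potentials grow by a factor $1+1/N$ per step, so
polynomial precision is enough.
\end{proof}

\subsection{Corrections that share their edges}

A row with $W$ entries costs about $\sqrt W$ in Lemma~\ref{lem:game}. We therefore
look for corrections whose long parts are shared by many chords. From now on
$L=\log\log N$.

\begin{lemma}\label{lem:local}
There is a constant $C_1$ with the following property. Given an ordered graph with
$r\le N$ chords and lengths $\nu\ge0$ on its tree $T$, we can compute in
polynomial time a scheme with $|S|\ge r/2$, all tolerances $1$, integral $\rho$,
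and
\[
\sum_{\text{chords }s}\rho_s\le\frac r{64},\qquad
\sum_{e\in T}\nu_e\rho_e\le C_1L\,\nu(T).
\]
\end{lemma}

\begin{proof}
Let $D=\lceil CL\rceil$ for a large constant $C$, and let
$\Delta=\lceil D\log^{20}N\rceil$. Then $\ln\Delta=O(L)$, and $(\ln\Delta)/D$
tends to $0$ as $C$ grows, uniformly in $N$.

\emph{Blocks.} List the $2r$ ends of the chords in depth-first order of $T$. Cut
the list into blocks of $D$ ends, the last possibly shorter. Join each end by a
tree path to the first end of its block, called the \emph{anchor}. The paths of one
block form a subtree. This subtree splits into at most $2D$ edge-disjoint
\emph{branches}, such that each path is a signed sum of branches. A tree edge
separates an interval of the list from the rest, so it lies in at most two
branches overall.

Let $P_0(s)$ be the walk from anchor to anchor through chord $s$. These walks have
total $\nu$-length at most $2D\nu(T)$. Discard the at most $r/4$ chords whose walk
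is longer than $8D\nu(T)/r$. The other chords form a multigraph on the set $V_0$
of blocks.

\emph{Stages.} Stage $j=0,1,\dots$ receives a multigraph on $V_j\subseteq V_0$.
Each of its edges is a chord $s$, represented by a walk $P_j(s)$ between anchors.
Let $R_j=2^{2^j}$. Start with an empty graph $\Gamma_j$ on $V_j$ and no
\emph{hubs}. Process the edges $s=uv$ \emph{from the latest to the earliest}, with
distances taken in the current $\Gamma_j$.
\begin{enumerate}
\item If $u$ and $v$ are within distance $2R_j$, put $s$ in $S$. Close $P_j(s)$
along a shortest path of $\Gamma_j$, and call the closed walk $F_s$.
\item Otherwise, suppose the balls of radius $R_j$ around $u$ and $v$ each have at
least $2^{R_j}$ vertices. For each of $u,v$ in turn, declare it a hub if no hub is
within distance $2R_j$. Extend $P_j(s)$ at both ends along shortest paths to the
nearest hubs. Call the result $P_{j+1}(s)$ and pass $s$ to the next stage.
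\item Otherwise add $s$ to $\Gamma_j$.
\end{enumerate}
Here an edge $s'$ of $\Gamma_j$ is traversed by the walk $P_j(s')$, and $V_{j+1}$
is the set of hubs. By induction, $P_j(s)$ uses $s$ once and otherwise only later
chords. So each $F_s$ is a correction.

We claim that $\Gamma_j$ has at most $2|V_j|$ edges. If not, it has a subgraph of
minimum degree at least $3$. Let $uv$ be the edge of this subgraph that was added
last. By Step~1 the girth exceeds $2R_j+1$. Hence, just before $uv$ was added, each
of $u,v$ was the root of a complete binary tree of depth $R_j$. Step~2 would then
have applied, a contradiction.

The balls around the hubs, each taken when the hub was declared, are disjoint. So
$|V_{j+1}|\le2^{-R_j}|V_j|$. It follows that $|V_j|\le4\cdot2^{-\sqrt{R_j}}|V_0|$,
and that $R_j\le\log^2N$ in every nonempty stage. Each walk $P_j(s)$ consists of
at most $\prod_{i<j}(4R_i+1)\le R_j^4$ walks of stage $0$. If $|V_0|=1$, all edges
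are loops and all $\Gamma_j$ are empty. Otherwise $|V_0|\le4r/D$. In both cases
\begin{equation}\label{eq:helpers}
|E(\Gamma_j)|=O\big(2^{-\sqrt{R_j}}\,r/D\big).
\end{equation}
In particular $|S|\ge r/2$ for large $C$.

\emph{The strategy.} The \emph{generators} are the branches and the walks
$P_j(s')$ with $s'\in\Gamma_j$. By construction $F_s-\one_s=\sum_ga_{gs}\,g$ with
$|a_{gs}|\le2$. Each $s$ uses at most $4D$ branches and at most $4R_j$ generators
of stage $j$, so at most $\Delta$ in all. Suppose $W_g$ chords use $g$. Split them
into groups of size $\Delta$ and at most one smaller group, make each group a row,
and play by Lemma~\ref{lem:game}. Then $|\sum_sa_{gs}\xi_s|\le B_g$ for an integer
\[
B_g=O(\sqrt{\ln\Delta})\,\big(\sqrt{W_g}+W_g/\sqrt\Delta\big),
\]
and we set $\rho=\sum_gB_g|g|$.

The generators of stage $j$ have $\sum W_g\le4R_jr$. By Cauchy--Schwarz
and~\eqref{eq:helpers},
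\[
\sum_j\sum_{g\text{ of stage }j}R_j^4B_g
=O(\sqrt{\ln\Delta})\sum_j\Big(R_j^{9/2}\,2^{-\sqrt{R_j}/2}\frac r{\sqrt D}
+R_j^5\frac r{\sqrt\Delta}\Big)=O\Big(r\sqrt{\frac{\ln\Delta}D}\Big).
\]
The left side bounds the sum of $\rho$ over the chords, which is therefore at most
$r/64$ for large $C$. Multiplying by $8D\nu(T)/r$ shows that these generators
contribute $O(\sqrt{D\ln\Delta})\,\nu(T)$ to $\sum_e\nu_e\rho_e$. The branches have
total length at most $2\nu(T)$ and $W_g\le D$, so the same bound holds for them.
Finally $\sqrt{D\ln\Delta}=O(L)$.
\end{proof}

\section{Two-Choice Assignment with Small Prefix Error}

We now round jobs that have two possible machines and the same size on both. Fix
an integer $h\ge8$ such that $\gamma=2/h$ satisfies $1/(1-\gamma)\le1+\epsilon$.

\begin{theorem}\label{thm:signs}
There is $A=O(L^{1/(1-\gamma)})$ with the following property. Given machines
$a_t\ne b_t$ and sizes $q_t\in[1/2,1]$ for at most $N$ jobs $t=1,2,\dots$, we can
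compute in expected polynomial time signs $\chi_t$ with
$\big\|\sum_{s\le t}\chi_sq_s(e_{a_s}-e_{b_s})\big\|_\infty\le A$ for all $t$.
\end{theorem}

\noindent{\bf Notation: The job graph.}
The graph $G$ has two vertices $(t,a_t)$ and $(t,b_t)$ of \emph{time} $t$ for each
job, and a root of time $\infty$. A \emph{track edge} leads from $(t,i)$ to the
next vertex of machine $i$, or to the root if there is none. The track edges form
a spanning tree. Chord $t$ leads from $(t,b_t)$ to $(t,a_t)$. If a circulation has
value $z_s$ on each chord $s$, then its values on the track edges are the
coordinates of the prefix sums $\sum_{s\le t}z_s(e_{a_s}-e_{b_s})$.

Given \emph{values} $\lambda\ge0$ on the chords and \emph{costs} $\ell\ge0$ on all
edges, a scheme is \emph{profitable} if $\lambda\cdot\tau>\ell\cdot\rho$. The
following lemma is proved in Section~\ref{sec:analysis}.

\begin{lemma}\label{lem:oracle}
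There is an integer $A=O(L^{1/(1-\gamma)})$ such that, whenever
\begin{equation}\label{eq:dual}
2\sum_t\lambda_t\ \ge\ 1+\frac12\sum_{\text{chords }t}\ell_t
+A\sum_{\text{track edges }e}\ell_e,
\end{equation}
we can find a profitable scheme in expected polynomial time. Its vectors
$\tau,\rho$ are integral, with encoding length bounded by a polynomial in $N$
alone.
\end{lemma}

\subsection{Algorithm}

\paragraph{Phase 1 (Choosing the schemes):}
Consider the system in $(\lambda,\ell)\ge0$ formed by~\eqref{eq:dual} and the
inequalities $\lambda\cdot\tau\le\ell\cdot\rho$ for all schemes. Run the ellipsoid
method with Lemma~\ref{lem:oracle} as the separation oracle. No point is ever
accepted. So the method stops after polynomially many calls, and the inequalities
that it has seen are already infeasible~\cite{GLS}. By Farkas' lemma there are
weights $\alpha_\omega\ge0$ on the schemes $\omega$ returned such that
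\[
\sum_\omega\alpha_\omega\tau^\omega_t\ge2,\qquad
\sum_\omega\alpha_\omega\rho^\omega_t\le\frac12,\qquad
\sum_\omega\alpha_\omega\rho^\omega_e\le A
\]
for all chords $t$ and track edges $e$. We find them by linear programming.

\paragraph{Phase 2 (Playing the schemes):}
Play all these schemes at once, taking the role of the adversary. At job $t$ let
$\eta_t=\sum_\omega\alpha_\omega\sum_{s<t}\xi^\omega_sF^\omega_s(t)$. Any partial
play can be completed, so~\eqref{eq:scheme} gives $|\eta_t|\le1/2$. The weighted
sum of the offered intervals is $[-u,v]$, with $u,v\ge0$ and $u+v\ge2$. The numbers
$q_t-\eta_t$ and $q_t+\eta_t$ are nonnegative and sum to at most $2$. Hence
$q_t-\eta_t\le v$ or $q_t+\eta_t\le u$. We can therefore choose the $\xi^\omega_t$
so that $\eta_t+\sum_\omega\alpha_\omega\xi^\omega_t=\chi_tq_t$ for a sign
$\chi_t$.

\medskip
The circulation $\sum_\omega\alpha_\omega\sum_s\xi_s^\omega F_s^\omega$ equals
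$\chi_tq_t$ on chord $t$, and has absolute value at most $A$ on every track edge.
This proves Theorem~\ref{thm:signs}, given Lemma~\ref{lem:oracle}.

\subsection{Analysis}\label{sec:analysis}

Lemma~\ref{lem:local} handles jobs whose values are within a factor $2$ of each
other. The difficulty is that there may be many scales of values, and we cannot
charge an edge once for every scale. We will show that each scale either removes
edges from further use, or provides a cheaper route around them, or can be played
together with other scales at no extra cost.

\subsubsection{A random tree}

Let $\pi=1/A$. Make each job a \emph{switch} independently with probability $\pi$,
and give each switch a uniformly random direction, from one of its machines to the
other. If $t$ is a switch from $i$ to $i'$, the parent of $(t,i)$ is $(t,i')$. The
parent of any other non-root vertex is the head of its track edge. This defines a
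spanning tree $\mathcal T$ of $G$, directed towards the root. In the rest of this
section, tree edges and tree paths refer to $\mathcal T$.

For a job $s$ that is not a switch, let $C_s$ be its fundamental cycle. It consists
of chord $s$ and two \emph{sides}, the tree paths from the ends of $s$ to their
meeting vertex. All other chords on $C_s$ are later than $s$, so $C_s$ is a
correction.

Let $e$ be the tree edge leaving a vertex $z$ of time $t$. For $u\le t$, let
$M_u(e)$ be the set of machines whose first vertex of time at least $u$ is a
descendant of $z$, where $z$ itself counts. A job $u<t$ \emph{separates} if exactly
one of its machines lies in $M_{u+1}(e)$. Let $W_e$ be $2$ plus the number of
separating jobs.

\begin{observation}\label{obs:W}
The edge $e$ lies on at most $W_e$ cycles $C_s$, and $|M_u(e)|\le W_e$ for all $u$.
Conditioned on the random choices of job $t$, we have
$\E[W_e^\gamma]=O(\pi^{-\gamma})$.
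\end{observation}

\begin{proof}
If $e\in C_s$, then exactly one end of $s$ is a descendant of $z$, so $s=t$ or $s$
separates. We have $|M_t|\le2$. Reveal the jobs $t-1,t-2,\dots$ in turn, as in the
usual duality between coalescing walks and the voter model. A job that does not
separate leaves $M_u$ unchanged. A separating job changes $|M_u|$ by $+1$ or $-1$
with probability $\pi/2$ each, and otherwise leaves it unchanged. This gives
$|M_u|\le W_e$.

No job separates once $M_u$ is empty. So $W_e-2$ is dominated by the time this lazy
walk takes to get from $2$ to $0$. The number $\Theta$ of actual moves satisfies
$\Pr[\Theta>y]=O(y^{-1/2})$, and given $\Theta$ the expected time is $\Theta/\pi$.
Since $\gamma\le1/4$, Jensen's inequality finishes the proof.
\end{proof}

The \emph{level} $J(e)$ is the least integer $J\ge0$ with $W_e\le2^{hJ}$. An edge
is \emph{$J$-light} if its level is at most $J$. Put
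\[
w_e=4^{J(e)}\le4W_e^\gamma,\qquad\Psi_0=\sum_{e\in\mathcal T}w_e\ell_e .
\]
A \emph{source} is a job $s$ that is not a switch and has $\lambda_s>0$ and
$\ell_s\le8\lambda_s$.

\begin{lemma}\label{lem:tree}
For any outcome of $\mathcal T$, we can compute in polynomial time a list of
schemes such that, if none is profitable, the sources have total value
$O(L)\,\Psi_0$. Their vectors $\tau,\rho$ are as in Lemma~\ref{lem:oracle}.
\end{lemma}

Let us first deduce Lemma~\ref{lem:oracle}. Write $\bar\lambda=\sum_t\lambda_t>0$.
By~\eqref{eq:dual}, the chords cost at most $4\bar\lambda$ in total and the track
edges at most $2\bar\lambda/A$. So the jobs with $\ell_s>8\lambda_s$ have value at
most $\bar\lambda/2$. The switches have expected value $\pi\bar\lambda$. By
Observation~\ref{obs:W},
\[
\E[\Psi_0]=O(\pi^{-\gamma})\,(4\pi\bar\lambda+2\bar\lambda/A)
=O(A^{\gamma-1})\,\bar\lambda .
\]
By Markov's inequality, with probability at least $1/2$ the sources have value at
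least $\bar\lambda/4$ and $\Psi_0=O(A^{\gamma-1})\bar\lambda$. If $A$ is a large
enough multiple of $L^{1/(1-\gamma)}$, the list then contains a profitable scheme.
We resample $\mathcal T$ until it does.

It remains to prove Lemma~\ref{lem:tree}. We fix $\mathcal T$ and assume that none
of the schemes built below is profitable.

\subsubsection{Notation}

A source has \emph{class} $k$ if $\lambda_s\in[2^k,2^{k+1})$, and $n_k$ is the
number of sources of class $k$. Let $H_k$ be the union of the tree paths to the
root from the ends of all sources of class at least $k$. Cut $H_k$ at these ends
and at its branching vertices. The resulting directed paths are its
\emph{segments}, and there are at most $4\sum_{k'\ge k}n_{k'}$ of them. An interior
vertex of a segment has exactly one incoming edge in $H_k$. For $k'\ge k$, each
segment of $H_{k'}$ and each side of a source of class $k'$ is a union of segments
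of $H_k$. We write $\tm(\sigma)$ for the time of the first vertex of $\sigma$.

Lengths $\nu\ge0$ on the tree edges are \emph{$k$-admissible} if each segment
$\sigma$ of $H_k$ comes with a \emph{route}. This is an integral vector $g_\sigma$
such that
\begin{itemize}
\item $g_\sigma-\sigma$ is a circulation that vanishes on all chords
$t\le\tm(\sigma)$, and
\item $\ell\cdot|g_\sigma|\le\nu(\sigma)$.
\end{itemize}
By adding routes, $k$-admissible lengths are also $k'$-admissible for $k'\ge k$.
For a source $s$ of class at least $k$, every segment $\sigma$ on $C_s$ has
$\tm(\sigma)\ge s$. So $C_s$ remains a correction when any of its segments are
replaced by their routes. Let $\hat C_s$ be the result of replacing all of them.

We work in rounds. We maintain a class $k_0$, some $k_0$-admissible lengths $\nu$,
and the potential $\Psi=\sum_{e\in H_{k_0}}w_e\nu_e$. Initially $k_0$ is the lowest
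class, $\nu=\ell$ and $g_\sigma=\sigma$, so $\Psi\le\Psi_0$. A round raises $k_0$.
It may also lower $\nu$, and it may \emph{record} some sources $s$ with tolerances
$\tau_s$. Its \emph{gain} is the decrease of $\Psi$ plus $\sum\lambda_s\tau_s$ over
the newly recorded sources. We stop when no source has class at least $k_0$.

Let $\delta=1/(8h)$ and $d(J)=8hJ+16$. A round begins by choosing $k\ge k_0$ that
maximizes $n_k2^{(1-\delta)k}$. Write $\theta=2^k$, $r=n_k$ and
$Q=\theta r/(8C_1L)$. Then
\begin{equation}\label{eq:decay}
n_{k'}\le r\,2^{-(1-\delta)(k'-k)}\qquad\text{for all }k'\ge k_0 .
\end{equation}
We will show that, for some $J$, the round can
\begin{equation}\label{eq:goal}
\text{move to $k_0=k+d(J)$ with gain at least }2^JQ/2048 .
\end{equation}
By~\eqref{eq:decay}, the classes that are passed have total value
$O(\theta r\,2^{\delta d(J)})=O(2^J\theta r)$, which is $O(L)$ times the gain.
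Lemma~\ref{lem:tree} therefore follows from~\eqref{eq:goal} together with
\begin{equation}\label{eq:recorded}
\sum_{s\text{ recorded}}\lambda_s\tau_s\le2\Psi_0 .
\end{equation}

\subsubsection{How a cycle meets the higher classes}

Write $H^J=H_{k+d(J)}$. If a segment $\sigma$ of $H^J$ has $J$-light edges, the
first and the last of them are its \emph{guards}.

\begin{observation}\label{obs:hang}
Suppose $C_s$ contains a $J$-light edge of $\sigma$ but neither guard. Then
$C_s\cap H^J$ is a subpath of $\sigma$ strictly between the guards. Its end vertices
are the vertices where the two sides of $s$ first meet $H^J$.
\end{observation}

\begin{proof}
The side containing the light edge joins $\sigma$ at a vertex $u$ after the first
guard, and ends at a vertex $v$ before the last guard. The other side reaches $v$
by an edge outside $\sigma$. Both $u$ and $v$ are interior to $\sigma$, so their
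other incoming edges are not in $H^J$. A tree path never leaves $H^J$ after meeting
it, so no earlier edge of either side is in $H^J$.
\end{proof}

A source $s$ of class $k$ is \emph{exceptional} if, for some $J$ and some segment
$\sigma$ of $H^J$, either (i) $C_s$ contains a guard of $\sigma$, or (ii) $C_s$
contains a $J$-light edge of $\sigma$ and $s\le\tm(\sigma)$. The other sources of
class $k$ are \emph{regular}.

\begin{claim}\label{cl:regular}
At least $r/2$ sources are regular.
\end{claim}

\begin{proof}
Fix $J$ and $\sigma$. Let $W=2^{hJ}$ and $t_0=\tm(\sigma)$, and let $e$ be the last
guard. At most $2W$ sources satisfy (i). Consider the sources that satisfy (ii) but
not (i), and the vertices at which their sides first meet $\sigma$. At most one
such vertex has time $t_0$. A side that meets $\sigma$ later than $t_0$ passes
through the first vertex after time $t_0$ of some machine. This machine lies in
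$M_{t_0+1}(e)$, and it determines where the side meets $\sigma$. So there are at
most $W+1$ such vertices, with at most $W$ gaps between consecutive ones. Each of
the cycles contains a whole gap that has a $J$-light edge, and such a gap lies on
at most $W$ cycles. Hence $\sigma$ accounts for at most $2W+W^2\le3W^2$ sources.

By~\eqref{eq:decay}, $H^J$ has at most $12r\,2^{-d(J)/2}$ segments. The number of
exceptional sources is thus at most $\sum_{J\ge0}36r\,2^{-2hJ-8}\le r/2$.
\end{proof}

Let $U$ be the set of tree edges on the cycles of regular sources.

\begin{claim}\label{cl:long}
$\nu(U)\ge Q$.
\end{claim}

\begin{proof}
Form an ordered graph whose tree is $H_k$, with each segment as a single edge, and
whose chords are the $r'\ge r/2$ regular sources. Give a segment $\sigma$ length
$\nu(\sigma)$ if it lies in $U$, and length $0$ otherwise. No circulation of this
graph uses a segment outside $U$. Take the scheme of Lemma~\ref{lem:local} and
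replace each segment in $U$ by its route. Then $F_s$ becomes
$\sum_{s'\ge s}F_s(s')\hat C_{s'}$, which is a correction in $G$. Each regular
source has $\lambda_s\ge\theta$ and $\ell_s\le16\theta$. So we obtain a scheme in
$G$ with
\[
\lambda\cdot\tau\ge\theta r'/2,\qquad
\ell\cdot\rho\le16\theta r'/64+C_1L\,\nu(U).
\]
We add it to the list. As it is not profitable,
$\nu(U)\ge\theta r'/(4C_1L)\ge Q$.
\end{proof}

An edge $e\in H_k$ is \emph{expiring} if $e\notin H^{J(e)}$. Consider a regular
source $s$ whose cycle has a tree edge that is not expiring, and let $J_s$ be the
least level of such an edge. That edge lies on a segment $\sigma_s$ of $H^{J_s}$.
By regularity, $s>\tm(\sigma_s)$ and Observation~\ref{obs:hang} applies. Let
$I_s=C_s\cap H^{J_s}$ be the resulting subpath of $\sigma_s$, and let $O_s$ be the
other tree edges of $C_s$. Both are unions of segments of $H_k$. Since $H^J$ shrinks
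as $J$ grows, the minimality of $J_s$ gives:
\begin{equation}\label{eq:IO}
\text{every edge of $I_s$ has level at least $J_s$, and every edge of $O_s$ is
expiring.}
\end{equation}

\begin{claim}\label{cl:family}
We can find a family $\mathcal F$ of these sources such that the paths $I_s$ are
pairwise disjoint, the sets $O_s$ are pairwise disjoint, and
$\sum_{s\in\mathcal F}\nu(I_s)\ge\frac12\nu(\bigcup_sI_s)$.
\end{claim}

\begin{proof}
Let $J_s\le J_{s'}$. Then $I_{s'}\subseteq H^{J_s}$, and each vertex of $I_s$ has
only one incoming edge in $H^{J_s}$. So the components of $\bigcup_sI_s$ are
directed paths. Take a minimal subfamily that covers all their edges, and number it
along each path. By minimality, the odd members are vertex-disjoint, and so are the
even members. Let $\mathcal F$ be whichever of the two has greater length.

Suppose $e\in O_s\cap O_{s'}$ for distinct $s,s'\in\mathcal F$ with
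$J_s\le J_{s'}$. The tree path from $e$ first meets $H^{J_s}$ at an end $z$ of
$I_s$. It first meets $H^{J_{s'}}$ at an end $z'$ of $I_{s'}$, and up to $z'$ it
lies on $C_{s'}$. Since $z\ne z'$, we have $z\notin H^{J_{s'}}$. Then no interior
vertex of $\sigma_s$ is in $H^{J_{s'}}$. So $C_{s'}$ contains the last guard of
$\sigma_s$, which contradicts the regularity of $s'$.
\end{proof}

\subsubsection{Proof of~\eqref{eq:goal}: the gain of a round}

We use that if a total $Y$ is divided among the levels $J\ge0$, then some level
receives at least $2^{-J-1}Y$.

\begin{description}
\item[Case 1: the expiring edges have length at least $Q/1024$.]
Choose $J$ such that those of level $J$ have length at least $2^{-J}Q/2048$. They
have weight $4^J$, and they leave the potential when we move to $k+d(J)$.
\end{description}

Otherwise, Claims~\ref{cl:long} and~\ref{cl:family} and~\eqref{eq:IO} give
$\sum_{\mathcal F}\nu(I_s)\ge Q/4$ and $\sum_{\mathcal F}\nu(O_s)\le Q/1024$. Call
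$s\in\mathcal F$ \emph{long} if $\nu(I_s)\ge64\theta$ and $\nu(O_s)\le\nu(I_s)/4$.
Call it \emph{short} if $\nu(I_s)<64\theta$ and $\nu(O_s)\le\theta/2$. The
remaining members have $\nu(I_s)\le128\,\nu(O_s)$, so their paths have total length
at most $Q/8$. Hence there are a level $J$ and a subfamily $\mathcal F'$, all long
or all short and all with $J_s=J$, such that
$\sum_{\mathcal F'}\nu(I_s)\ge2^{-J}Q/32$.

\begin{description}
\item[Case 2: the members of $\mathcal F'$ are long.]
Halve $\nu$ on $I_s$ for each $s\in\mathcal F'$, and move to $k+d(J)$.
By~\eqref{eq:IO} the potential falls by at least $2^JQ/64$. We must supply a route
for each segment $\sigma$ of $H^J$. Add up the routes of the segments of $H_k$ in
$\sigma$. Then, for each $s\in\mathcal F'$ with $\sigma_s=\sigma$, add
$\pm\hat C_s$ with the sign that cancels the routes along $I_s$. This is allowed
because $s>\tm(\sigma)$. It replaces the term $\nu(I_s)$ in the cost bound by
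$\nu(O_s)+\ell_s\le\nu(I_s)/4+16\theta\le\nu(I_s)/2$. So the new lengths are
admissible.

\item[Case 3: the members of $\mathcal F'$ are short.]
Record each $s\in\mathcal F'$ with $\tau_s=4^J$, and move to $k+d(J)$. Since
$\lambda_s\ge\theta>\nu(I_s)/64$, the gain is at least $2^JQ/2048$.
\end{description}

\subsubsection{Proof of~\eqref{eq:recorded}: playing the recorded sources}

All recorded sources go into one scheme. Let $F_s$ be $C_s$ with the segments in
$O_s$ replaced by their routes from the round in which $s$ was recorded. The path
$I_s$ is left unchanged.

Suppose $I_s$ and $I_{s'}$ share an edge. Then $s$ and $s'$ were recorded in
different rounds, say $s'$ in the later one. In the notation of the earlier round,
$I_{s'}$ is a union of segments of $H^{J_s}$. So
$I_{s'}\supseteq\sigma_s\supseteq I_s$, and $s'\le\tm(\sigma_s)<s$. In other words,
of two paths that share an edge, the one played first contains the other.

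Consequently, when $s$ is played, the earlier sources have sent one common amount
$Y$ along every edge of $I_s$ through their own paths $I_{s'}$. Offer the interval
for which the contribution of $s$ on $I_s$ has the sign opposite to $Y$. The new
amount has absolute value at most $\max\{|Y|,\tau_s\}$. By~\eqref{eq:IO}, the amount
on an edge $e$ therefore never exceeds $w_e$. So we have a scheme with
\[
\rho=w+\sum_s\tau_s\sum_{\sigma\subseteq O_s}|g_\sigma|,\qquad
\ell\cdot\rho\le\Psi_0+\frac12\sum_s\lambda_s\tau_s ,
\]
where $w$ is zero outside $\mathcal T$. We add it to the list. As it is not
profitable, \eqref{eq:recorded} follows.

Each round passes a nonempty class, so there are at most $N$ rounds. Only the
levels $J=O(\log N)$ that occur need to be examined. In one round the entries of
the routes grow by at most a factor polynomial in $N$. So the construction takes
polynomial time, and all the vectors $\tau,\rho$ are integral with encoding length
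polynomial in $N$. This proves Lemma~\ref{lem:tree}, and with it
Theorem~\ref{thm:signs}.

\section{Rounding the Fractional Schedule}

We first extend Theorem~\ref{thm:signs} to all restricted assignment instances.

\begin{lemma}\label{lem:restricted}
There is an integer $B=O((\log\log n)^{1+\epsilon})$ with the following property.
Given sizes $q_j>0$ and a fractional assignment $x$, we can sample in expected
polynomial time an integral assignment $X$ with $\E[X]=x$ such that, always,
\[
\Big|\sum_{j=s}^tq_j(X_{ij}-x_{ij})\Big|\le B\max\{q_j:x_{ij}>0\}
\qquad\text{for all $i$ and all $s\le t$.}
\]
\end{lemma}

\begin{proof}
Round the jobs with $q_j\in(2^{k-1},2^k]$ separately for each $k$. The error bounds
on a machine form a geometric series, so we may assume $q_j\in[1/2,1]$. Let
$K=\lceil\log n\rceil$. By systematic sampling, round the entries of each job to
neighboring multiples of $2^{-K}$, keeping their sum and their expectations. This
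changes every interval sum by at most $1$.

For $l=K,\dots,1$, the entries are multiples of $2^{-l}$, and each job has an even
number of odd multiples. Pair these up, and view each pair as a two-choice job of
size $q_j$. There are at most $N=n^2$ pairs, which we order by $j$. Take the signs
of Theorem~\ref{thm:signs}, and negate them all with probability $1/2$. Move
$2^{-l}$ within each pair as its sign dictates. All entries become multiples of
$2^{-l+1}$, expectations are preserved, and every prefix sum changes by at most
$2^{-l}A$. Summing over $l$ proves the lemma.
\end{proof}

\subsection{Description of Algorithm}

In a \emph{linear exchange market}, each agent owns a bundle of divisible goods and
has a linear utility. An equilibrium consists of positive prices and an allocation
of all the goods, in which every agent spends exactly the value of its bundle, and
only on goods of maximum utility per unit price. Suppose every good is owned by
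someone, and each agent has positive utility for exactly the goods that it owns.
Then the market splits into irreducible markets, so an equilibrium exists and can
be computed in polynomial time~\cite{Jain,DM}.

We now give the algorithm of Theorem~\ref{thm:round}. Ignore machines that $x$ does
not use, and scale the others so that $p_i^{\max}=1$. Let $R=12B$.

\vspace{2mm}
\noindent{\bf Pricing Procedure:}
There is a good $(i,j)$ for every machine $i$ and job $j$, and there are two kinds
of agents.
\begin{enumerate}
\item For each $i$ with $x_{ij}>0$, job $j$ owns $p_{ij}x_{ij}$ units of $(i,j)$
and has utility $1/p_{ij}$ per unit.
\item For each $i$ and each $j<n$, a \emph{trader} owns $R$ units of each of
$(i,j)$ and $(i,j+1)$, and has utility $1$ per unit of either.
\end{enumerate}
Compute an equilibrium, with prices $c_{ij}$. Say that job $j$ buys
$p_{ij}\tilde x_{ij}$ units of $(i,j)$. It can afford its own bundle, so
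$\sum_i\tilde x_{ij}\ge1$. Scale each job down to get a fractional assignment
$x'\le\tilde x$. A job buys only goods of maximum utility per price. Hence
$c_{ij}p_{ij}$ takes the same value $q_j$ on all machines with $x'_{ij}>0$.

\vspace{2mm}
\noindent{\bf Rounding Procedure:}
On each machine $i$, cut $1,\dots,n$ greedily into \emph{pieces}. A piece that
starts at price $c$ continues for as long as the prices $c_{ij}$ stay in
$[c/2,2c]$. Treat each piece as a separate machine, and apply
Lemma~\ref{lem:restricted} to $x'$ with the sizes $q_j$. Output the resulting
assignment $X$.

\subsection{Analysis}

\subsubsection{Proof of Theorem~\ref{thm:round}}

Fix a machine and drop the index $i$. Let
$d_j=\max\{c_j/c_{j+1},\,c_{j+1}/c_j\}-1$. Fix an interval $[s,t]$ and put
$\bar d=\sum_{j=s}^{t-1}d_j$.

Trader $j$ spends everything on the cheaper of its two goods. It therefore ends with
$Rd_j$ more units than it owned. The two traders at the ends of $[s,t]$ each give
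up at most $R$ units of the goods in $[s,t]$. Since the market clears,
\begin{equation}\label{eq:slack}
\sum_{j=s}^tp_j(x'_j-x_j)\le2R-R\bar d .
\end{equation}
For $[s,t]=[1,n]$ there are no traders at the ends, so the left side is at most
$0$. As $\E[X]=x'$, this proves Property~(b).

Now let $[s',t']$ be the intersection of $[s,t]$ with a piece that starts at price
$c$. Put $Y_u=\sum_{j=s'}^uq_j(X_j-x'_j)$. Jobs that use this piece have
$q_j=c_jp_j\le2c$, so $|Y_u|\le2Bc$. Also $|1/c_u-1/c_{u+1}|\le2d_u/c$ within the
piece. Summation by parts gives
\[
\sum_{j=s'}^{t'}p_j(X_j-x'_j)
=\frac{Y_{t'}}{c_{t'}}+\sum_{u=s'}^{t'-1}Y_u\Big(\frac1{c_u}-\frac1{c_{u+1}}\Big)
\le4B+4B\sum_{u=s'}^{t'-1}d_u .
\]
The price changes by a factor above $2$ from the start of one piece to the start of
the next, so the $d_j$ in between sum to at least $\ln2$. Hence $[s,t]$ meets at
most $2+2\bar d$ pieces, and
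$\sum_{j=s}^tp_j(X_j-x_j')\le8B+12B\bar d$. Adding~\eqref{eq:slack} cancels the
term in $\bar d$. This proves Property~(a) with $\Lambda=32B$.

\subsubsection{Proof of Theorem~\ref{thm:main}: bounding the flow times}

Number the jobs in order of release.

\vspace{2mm}
\noindent{\bf Maximum flow time:}
Round a solution of~\eqref{eq:lp} by Theorem~\ref{thm:round}, and let each machine
process its jobs in order of release. The work that a machine receives during
$[t',t]$ is at most $t-t'+(1+\Lambda)F$. For a job $j$, take $t=r_j$ and let $t'$ be
the start of the busy period containing $r_j$. Then
$C_j-r_j\le(1+\Lambda)F\le(1+\Lambda)\OPT$.

\vspace{2mm}
\noindent{\bf Total flow time:}
Take $x$ with $\REL(x)\le4\,\OPT$. Apply Theorem~\ref{thm:round}, treating each pair
of a machine and a size class as a separate machine. Summing Property~(a) over the
size classes up to $k$ gives $V^X_{ik}(t)\le V^x_{ik}(t)+2^{k+1}\Lambda$. By
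Property~(b), the total work $Z=\sum_{i,j}p_{ij}X_{ij}$ has $\E[Z]\le\REL(x)$.

Each machine gives preemptive priority to lower size classes, and follows the order
of release within a class. At most one job per class is partly processed. So the
number of unfinished jobs of class $k$ on machine $i$ at time $t$ is at most
\[
1+2^{1-k}V^X_{ik}(t)\le1+4\Lambda+2^{1-k}V^x_{ik}(t).
\]
Integrate over the times at which the machine is busy, and sum over the machines.
The jobs of class $k$ then have total flow time at most
$(1+4\Lambda)Z+2\sum_i2^{-k}\int V^x_{ik}(t)\,dt$.

Classes with $2^{k-1}\ge Z$ receive no jobs. The jobs in classes with $2^k\le Z/n^2$
have total work at most $Z/n$ and have priority over all others, so their total flow
time is at most $Z$. Only $O(\min\{\log n,\log P\})$ classes remain. The expected
total flow time is therefore $O(\Lambda\min\{\log n,\log P\})\,\REL(x)$, which
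completes the proof of Theorem~\ref{thm:main}.

\end{document}
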